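# Integrability of Courant algebroids and the Lagrangian conjecture of Mehta and Tang

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mehta and Tang integrated exact Courant algebroids to symplectic 2-groupoids and conjectured that Dirac structures integrate to Lagrangian sub-2-groupoids. We treat arbitrary Courant algebroids. The canonical 2-groupoid is smooth if and only if certain monodromy groups are uniformly discrete. In that case it is symplectic, it has a finite-dimensional model, and every Dirac structure integrates to a Lagrangian immersion. The condition holds for all transitive Courant algebroids, but fails in general. We also prove the Mehta–Tang conjecture in its original form.

## 1. Introduction

Liu, Weinstein and Xu [LWX] asked which global object integrates a Courant algebroid. Ševera [Se], following Sullivan, proposed the following candidate.

A *Lie 2-algebroid* $\mathcal M$ over $M$ is an $NQ$-manifold with coordinates in degrees $0,1,2$. It has a tangent complex of vector bundles $C\xrightarrow{\ell}E\xrightarrow{\rho}TM$. A Courant algebroid $E$ is the same as a Lie 2-algebroid with a $Q$-invariant symplectic form of degree 2 [R]. In that case $C=T^*M$ and $\ell=\rho^*$.

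A *solution* on a manifold with corners $\Sigma$ is a dg map $T[1]\Sigma\to\mathcal M$. Put $I=[0,1]$. Two solutions are *homotopic*, $\varphi\sim\varphi'$, if they are the ends of a solution on $\Sigma\times I$ whose restriction to $\partial\Sigma\times I$ is pulled back from $\partial\Sigma$. Let $K_n$ be the space of smooth solutions on $\Delta^n$. The candidate is Duskin's truncation $X=\Pi_2(\mathcal M)=\tau_{\le2}K$, so that
$$X_0=M,\qquad X_1=K_1,\qquad X_2=K_2/\!\sim .$$

### Previous results

- Mehta and Tang [MT] proved that $X$ is a symplectic Lie 2-groupoid when $E$ is exact. An integrable Dirac structure then gives an isotropic sub-2-groupoid. They proved that it is Lagrangian at the units, and everywhere for graphs of closed 2-forms. The general case is their Conjecture 5.2. For Poisson structures, the corresponding Lagrangian property was proved by Cattaneo and Contreras [CC].
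- Ševera and Širaň [SS] proved that $K$ is always a Kan simplicial manifold. They integrated every Courant algebroid to *local* symplectic 2-groupoids, defined locally on $M$ and glued up to coherent homotopy. They explicitly left the truncation aside.
- For smoothness of the truncation, Henriques [H, Theorem 7.5] gave a criterion when $M$ is a point, and Zhu [Z] treated ordinary Lie algebroids.
- Other constructions cover exact Courant algebroids [LS, SZ], doubles of Lie bialgebroids that come from double groupoids [MT1], constant Courant algebroids [MT2], and quadratic Lie algebras [CZ]. Transitive Courant algebroids have been integrated when they contain a Manin triple satisfying integrability assumptions [A, AKR].

To my knowledge, no global integrability criterion was known for general Courant algebroids.

### New results

Let $q:K_2\to X_2$ be the quotient map, and let $\mathcal H_\varphi$ be the space of initial velocities of homotopies starting at $\varphi$. Call $\mathcal M$ **integrable** if $X_2$ is a smooth leaf space. This means that, with its quotient smooth structure, $X_2$ is a Fréchet manifold, and $\ker d_\varphi q=\mathcal H_\varphi$ for all $\varphi$. As usual for groupoids, manifolds other than the base need not be Hausdorff.

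For $k\in\ker\ell_x$, let $\iota(k)$ be the solution on $I^2$ with components $(x,0,k\,ds\wedge dt)$ in degrees $0,1,2$. The **monodromy group** at $x$ is
$$\mathcal N_x=\{k\in\ker\ell_x:\ \iota(k)\sim\iota(0)\}.$$
The monodromy is **uniformly discrete** if some neighbourhood of the zero section of $C$ contains no nonzero element of any $\mathcal N_x$.

**Theorem A.** *A Lie 2-algebroid is integrable if and only if its monodromy is uniformly discrete. In that case $\Pi_2(\mathcal M)$ is a Fréchet Lie 2-groupoid.*

This is the analogue in degree 2 of the theorem of Crainic and Fernandes [CF].

**Theorem B.** *Let $E$ be a Courant algebroid with uniformly discrete monodromy.*

1. *$X_2$ carries a canonical closed, multiplicative, weakly nondegenerate 2-form $\omega$.*
2. *Let $\mathcal L\subset\mathcal M$ be a closed Lagrangian $NQ$-submanifold, for example $D[1]$ for any Dirac structure $D$, whether or not $D$ integrates to a Lie groupoid. Then $\Pi_2(\mathcal L)$ is a Lie 2-groupoid, and $\Pi_2(\mathcal L)_2\to X_2$ is a Lagrangian immersion: the image of every tangent space equals its $\omega$-orthogonal.*
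3. *There is a finite-dimensional Lie 2-groupoid $\mathcal G$ over $M$, with $\dim\mathcal G_2=2\dim\mathcal G_1=2(\dim M+\operatorname{rk}E)$, and an equivalence $\mathcal G\to X$ in the sense of Section 5. The pullback of $\omega$ is 2-shifted symplectic in the sense of [CZ].*

**Corollary C.** *Theorem B applies to every transitive Courant algebroid, and to the standard double $\mathsf A\oplus \mathsf A^*$ of every Lie algebroid $\mathsf A$. There is a regular Courant algebroid over $S^3\times\mathbb R$ that is not integrable.*

Mehta and Tang use maps of finite differentiability and ask for a submanifold, so we prove their conjecture separately.

**Theorem D.** *Conjecture 5.2 of [MT] holds. For every integrable Dirac structure $D$ in an exact Courant algebroid, $L_D$ is an embedded Lagrangian submanifold of $\mathrm{LWX}_2(M)$.*

As in [MT], integration always refers to the Sullivan–Ševera construction. We make no claim that the non-integrable examples lack integrations in other senses, such as stacky ones.

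## 2. Gauge flows

A family of solutions is smooth if its components are jointly smooth. A family in a quotient is smooth if it lifts locally to a smooth family. A map is smooth if it preserves smooth families. On open subsets of Fréchet spaces this is the usual notion, and smooth maps are continuous [KM]. "Small" refers to the $C^\infty$ topology, and a submersion is a map that is locally a projection. All the ODEs and implicit equations that we solve have finite-dimensional unknowns, so their solutions depend smoothly and continuously on parameters.

From now on $\Sigma$ is a product of simplices. Restriction of a form to a face means pullback. Compatible forms on a union of facets extend to $\Sigma$ by a continuous linear operator: use inclusion–exclusion in corner charts and a partition of unity.

### 2.1 The Cauchy problem

In local coordinates a solution is a triple $(x,a,b)$ of forms of degrees $0,1,2$ satisfying
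$$dx=\rho a,\qquad da=\ell b+c(a,a),\qquad db=\Gamma(a,b)+R(a,a,a).\tag{1}$$
The coefficients depend on $x$, the maps $c$ and $R$ are skew, and $\rho\ell=0$. The solutions $(x,0,0)$ with $x$ constant are called *constant*.

For $(x,\ a+du\,\varepsilon,\ b+du\wedge\eta)$ on $\Sigma\times I_u$, the $du$-components of (1) are
$$\begin{aligned}\partial_ux&=\rho\varepsilon,\\ \partial_ua&=d\varepsilon+\ell\eta+2c(\varepsilon,a),\\ \partial_ub&=d\eta+\Gamma(\varepsilon,b)-\Gamma(a,\eta)+3R(\varepsilon,a,a).\end{aligned}\tag{2}$$
By [SS, Proposition 3.1], if (2) holds and the restriction to $u=0$ is a solution, then (1) holds on $\Sigma\times I$.

Thus a solution on $\Sigma\times I$ is determined by its initial value and its *Cauchy data* $(\varepsilon,\eta)$. These data are arbitrary as long as the ODE for $x$ is solvable, because the other two ODEs are successively linear.

### 2.2 Flows

We use the inner symmetries of the $Q$-bundle $T[1]\Sigma\times\mathcal M$, as in [KS]. Fix a relatively compact open set $O\subset M$ containing the images of the solutions under consideration. Choose finitely many compactly supported vector fields $\mathbf e_i$ of degree $-1$ and $\mathbf c_j$ of degree $-2$ on $\mathcal M$ whose leading terms span $E$ and $C$ over $O$. Call them *generators*.

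A *gauge parameter* is a smooth family
$$w_u=\sum f^i_u\mathbf e_i+\sum\theta^j_u\mathbf c_j,\qquad f_u^i\in C^\infty(\Sigma),\quad\theta_u^j\in\Omega^1(\Sigma),\quad u\in I.$$

**Lemma 1.** *A gauge parameter $w$ defines a diffeomorphism $g^w$ of the space of solutions on $\Sigma$. For each $\varphi$ it also defines a solution on $\Sigma\times I$ from $\varphi$ to $g^w\varphi$, called the trajectory. Both are smooth in $(w,\varphi)$ and commute with pullback in $\Sigma$.*

*Conversely, every solution $\Phi$ on $\Sigma\times I$ with image in $O$ is a trajectory of a parameter $w(\Phi)$. This parameter is smooth in $\Phi$, commutes with pullback in $\Sigma$, and vanishes if $\Phi$ is pulled back from $\Sigma$.*

*Proof.* On $T[1]\Sigma\times\mathcal M$, the vector field
$$[d+Q,w_u]=\sum\big(df^i\,\mathbf e_i+f^i[Q,\mathbf e_i]\big)+\sum\big(d\theta^j\,\mathbf c_j-\theta^j[Q,\mathbf c_j]\big)\tag{3}$$
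has degree zero, is vertical over $T[1]\Sigma$, and commutes with $d+Q$. Its flow exists for $u\in I$, since it has compact support and the equations in positive degrees are successively linear. Solutions are the dg sections of this bundle, so the flow moves $\varphi$ through solutions $\varphi_u$. Put $g^w\varphi=\varphi_1$. The trajectory is the dg map $F\mapsto\varphi_u^*F+du\wedge\varphi_u^*(w_uF)$.

Conversely, fix right inverses of the surjections from trivial bundles onto $E|_O$ and $C|_O$ defined by the generators. Use them to choose $f^i$ reproducing $\varepsilon$, and then $\theta^j$ reproducing $\eta$. Uniqueness for the flow of (3) shows that $\Phi$ is the trajectory. ∎

We call the maps $g^w$ *flows*. Lemma 1 has three consequences.

**(F1) Invariance.** Flows preserve homotopy, as one sees by pulling $w$ back to $\Sigma\times I$. Hence they preserve $\mathcal H$ and act compatibly on $X_2$, on edges and on horns. Moreover, $\varphi\sim\varphi'$ if and only if $\varphi'=g^w\varphi$ for some $w$ vanishing on $\partial\Sigma$. In particular $\mathcal H_\varphi$ is a vector space.

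**(F2) Homogeneity.** Every solution is carried to a constant by a flow. Indeed, pull it back along a contraction of $\Sigma$ and apply Lemma 1.

**(F3) Homotopy extension.** If $Z$ is a union of facets, a solution on $\Sigma\times\{0\}\cup Z\times I$ extends to $\Sigma\times I$, smoothly in the given data. Indeed, extend the gauge parameter from $Z$.

Applying (F3) to the radial expansion of a horn from its apex shows that horns in $K$ have fillers, locally smoothly in families.

Our relation $\sim$ on $K_2$ agrees with Duskin's, which asks for a tetrahedron with faces $d_2=\varphi$ and $d_3=\varphi'$ and with the other two faces degenerate. Such a tetrahedron gives a homotopy by pullback along $(t_0,t_1,t_2,u)\mapsto(t_0,t_1,(1-u)t_2,ut_2)$. Conversely, use (F3) to deform one face of $s_2\varphi$. So $X$ has unique horn fillers above degree 2, by [H, Lemma 3.6].

Each $\mathcal N_x$ is a group. Indeed, by (2), for $k\in\ker\ell_x$ a flow with $\varepsilon=0$ and $\eta=tk\,ds$ at $x$ takes $\iota(k')$ to $\iota(k'-k)$, and (F1) applies.

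### 2.3 Linearization at a constant

Near a constant, $K_1$ has the chart $(x(0),a)$. On $\Delta^2=\{s,t\ge0,\ s+t\le1\}$, the edge $s=0$ and the Cauchy data in the $s$-direction give a chart of $K_2$. By (F2), $K_1$ and $K_2$ are manifolds and the endpoint maps $K_1\to M$ are submersions.

At a constant triangle, $TK_2$ consists of all triples $Y=(v,\alpha,\beta)$ of forms with values in $T_xM$, $E_x$, $C_x$ such that $dv=\rho\alpha$ and $d\alpha=\ell\beta$. Put
$$Y_{\varepsilon,\eta}=(\rho\varepsilon,\ d\varepsilon+\ell\eta,\ d\eta).$$
By (2), $\mathcal H$ consists of the $Y_{\varepsilon,\eta}$ with $\varepsilon$ and $\eta$ vanishing on the boundary.

**Lemma 2.** *At a constant triangle, $Y\in\mathcal H$ if and only if $v$ and $\alpha$ vanish on $\partial\Delta^2$ and $\int\beta=0$.*

*Proof.* Necessity follows from Stokes' theorem. Conversely, take a primitive $\eta$ of $\beta$. Its boundary integral is zero, so after subtracting an exact form we may assume that it vanishes on the boundary. Then $\alpha-\ell\eta$ is closed and vanishes on the boundary, so it equals $d\varepsilon$ with $\varepsilon$ zero there. Finally $v-\rho\varepsilon$ is constant, hence zero. ∎

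## 3. Proof of Theorem A

### 3.1 Reduction to caps

A *cap* is a solution on $I_s\times I_t$ that is constant on the three sides $s=0$, $s=1$ and $t=0$. The constant is its base point, and the side $t=1$ is its top. Let $B$ be the space of caps and $\bar B=B/\!\sim$.

Fix $j\in\{0,1,2\}$. Let $o$ be the $j$-th vertex of $\Delta^2$ and $e(s)$ the opposite edge. The horn space $\Lambda_j=K_1\times_MK_1$ is a manifold, and it maps to $M$ by evaluation at $o$. Let $U\subset\Lambda_j$ be the open set of horns with image in $O$.

For $\lambda\in U$, contracting the horn to $o$ gives a gauge parameter on the horn. Extend it linearly to a parameter $w(\lambda)$ on $\Delta^2$, which is zero when $\lambda$ is constant. Put $\pi(s,t)=(1-t)o+te(s)$.

**Lemma 3.** *The map $[\varphi]\mapsto\big(\lambda,[\pi^*g^{w(\lambda)}\varphi]\big)$, where $\lambda$ is the horn of $\varphi$, is a diffeomorphism $X_2|_U\to U\times_M\bar B$.*

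*Proof.* The flow $g^{w(\lambda)}$ identifies triangles with horn $\lambda$ and triangles with constant horn at $\lambda(o)$. By (F1), it suffices to treat $\pi^*$ on triangles with constant horn.

Given a cap $h$, (F3) gives a solution $\Psi$ on $\Delta^2\times I$ that is constant on the bottom and over the horn, and equals $h$ on $e\times I$. Its top $\hat h$ depends smoothly on $h$. Consider the three maps $I^2\to\Delta^2\times I$ given by
$$(e(s),t),\qquad(\pi(s,t),t),\qquad(\pi(s,t),1).$$
The linear homotopies between consecutive maps fix the side $t=1$ and keep each other side in a face where $\Psi$ is constant. Pulling back $\Psi$ gives $h\sim\pi^*\hat h$.

Now suppose that $\pi^*\varphi_0\sim\pi^*\varphi_1$. Define a solution on $\partial(\Delta^2\times I_u)\times I_t$ as follows. At $u=0,1$, pull back $\varphi_u$ by $(z,t)\mapsto(1-t)o+tz$. Over $e$ use the given homotopy, and over the horn use the constant. This solution is constant at $t=0$. Extend it by (F3) and restrict to $t=1$ to get $\varphi_0\sim\varphi_1$.

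So $\pi^*$ is bijective on classes, with smooth inverse $[h]\mapsto[\hat h]$. ∎

### 3.2 A normal form for small caps

Work in coordinates centred at a point of $M$, with $E$ and $C$ trivialized. Let $m=\dim M$ and $\mathcal V=\{\nu\in C^\infty(I,E):\int\nu=0\}$.

**Lemma 4.** *There are smooth maps $\sigma:\mathbb R^m\times\mathcal V\times C\to B$ and $r:B\to\mathbb R^m\times\mathcal V\times C$, defined near $0$ and near the constant cap, with the following properties.*

1. *$r\sigma=\mathrm{id}$ and $\sigma r(h)\sim h$.*
2. *If $r(h)=(x,\nu,p)$, then $x$ is the base point of $h$ and $\nu$ is the mean-zero part of $a(\partial_s)$ on the top. At a constant cap, $dp(v,\alpha,\beta)=\int\beta$.*
3. *The top of $\sigma(x,0,k)$ is constant if and only if $\ell_xk=0$, and then $\sigma(x,0,k)=\iota(k)$.*

*Proof.* **Step 1: coordinates on $B$.** Consider a solution on $I_s\times\Sigma$ equal to the constant $x$ at $s=0$. Write $A=\iota_{\partial_s}a$ and $\mathbf F=\iota_{\partial_s}b$ for its Cauchy data. By the second equation of (2),
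$$a|_{s=1}=P_{x,A}(d_\Sigma A,\mathbf F).\tag{4}$$
Here $P_{x,A}:C^\infty(I,E)\times C^\infty(I,C)\to E$ is linear and depends smoothly on $x$ and on the small path $A\in C^\infty(I,E)$. We have
$$P_{x,0}(\dot A,F)=\int_0^1(\dot A+\ell_xF)\,ds.$$
In particular, for small $A$, the map $y\mapsto P_{x,A}(y,0)$ is invertible on constants $y\in E$.

Take $\Sigma=I_t$, and write $\mathbf F=F\,dt$ and $A=V(s,t)+y(t)$ with $\int V\,ds=0$. The solution is a cap exactly when $V(\cdot,0)=0$, $y(0)=0$ and
$$P_{x,V+y}(\partial_tV+y',F)=0.\tag{5}$$
This is an ODE for $y$, solvable on $I$ for small data. So $(x,V,F)$, with $V(\cdot,0)=0$, is a chart of $B$ near the constant cap.

**Step 2: a criterion for homotopy.** Let $h_u=(x,V_u,F_u)$ be a path of small caps with $x$ fixed. Consider the solution on $I_s\times I_t\times I_u$ that is constant at $s=0$ and has Cauchy data
$$A=V_u+y_u,\qquad\mathbf F=F_u\,dt+\mu(t,u)\,du,$$
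with $\mu$ to be chosen. Its slices are the $h_u$. Write $a_t=a(\partial_t)$, $a_u=a(\partial_u)$ and $b_{tu}=b(\partial_t,\partial_u)$. By (2),
$$\partial_sb_{tu}=\partial_t\mu-\partial_uF+\Gamma(A,b_{tu})-\Gamma(a_t,\mu)+\Gamma(a_u,F)+6R(A,a_t,a_u).$$
Here $a_t$ is determined by $h_u$, and $a_u$ is linear in $(\partial_uA,\mu)$.

For each $u$, the condition $b_{tu}|_{s=1}=0$ is therefore an inhomogeneous linear ODE for $\mu(\cdot,u)$, with leading coefficient close to the identity. Solve it with $\mu(0,u)=0$. Then
$$\mu(1,u)=\Theta_{h_u}(\partial_uV,\partial_uF),$$
where $\Theta_h$ is linear, $C$-valued and smooth in $h$. At a constant cap,
$$\Theta(\dot V,\dot F)=\iint\dot F\,ds\,dt.\tag{6}$$

We claim that *if $V_u(\cdot,1)$ is independent of $u$ and $\mu(1,u)=0$ for all $u$, then $h_0\sim h_1$.* We check the four lateral faces.

- The face $s=0$ is constant by construction.
- On $t=0$ the Cauchy data vanish, so this face is constant.
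- On $s=1$ we have $a_t=0$ and $b_{tu}=0$, and the solution is constant at $t=0$. By Cauchy uniqueness in $t$, this face is constant.
- On $t=1$ we have $\mathbf F=0$, and $a_u=0$ at $s=1$. Then (4) gives $P_{x,A}(\partial_uy_u(1),0)=0$, so $y_u(1)$ is independent of $u$. This face is therefore pulled back from $I_s$.

**Step 3: the maps.** Let $\sigma(x,\nu,p)$ be the cap with $V=t\nu(s)$ and $F=p$. For $h=(x,V,F)$, put $\nu=V(\cdot,1)$ and
$$h_u=\big(x,\ (1-u)V+ut\nu,\ (1-u)F+p(u)\big),\qquad p(0)=0.$$
By (6), the equation $\Theta_{h_u}(t\nu-V,\ p'(u)-F)=0$ is an ODE for $p(u)\in C$. Its solution is zero when $h$ is constant, so it exists on $I$ for small $h$. Set $r(h)=(x,\nu,p(1))$.

Step 2 gives $h\sim\sigma r(h)$. If $h=\sigma(x,\nu,p)$, the solution is $p(u)=up$, so $r\sigma=\mathrm{id}$. Linearizing the ODE and using (6) gives property 2.

**Step 4: property 3.** For $\sigma(x,0,k)$, equation (5) is autonomous:
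$$y'=G(x,y)k,\qquad G(x,0)=-\ell_x.$$
If $\ell_xk=0$, then $y\equiv0$ and the cap is $\iota(k)$.

Conversely, suppose that the top is constant, so $y(1)=y(0)=0$. We use a period bound, as in [CF]. Since $\int y'=0$,
$$\sup|y'|\le\sup|y''|\le\mathrm{const}\cdot|k|\,\sup|y'|.$$
For small $k$ this forces $y\equiv0$, and so $\ell_xk=0$. ∎

### 3.3 Sufficiency

Assume that the monodromy is uniformly discrete.

**The map $z\mapsto[\sigma(z)]$ is injective near $0$.** For $z=(x,\nu,p)$, let $g_z$ be the flow associated by Lemma 1 with the pullback of $\sigma(z)$ along $(s,t,u)\mapsto(s,(1-u)t)$. Its parameter vanishes on the three constant sides. So $g_z$ preserves caps and their base points. It takes $\sigma(z)$ to a constant, and $g_0=\mathrm{id}$.

Let $\kappa(z,\tilde p)$ be the last component of $r\big(g_z\sigma(x,\nu,\tilde p)\big)$. It is smooth near zero and satisfies $\kappa(z,p)=0$ and $\kappa(0,\tilde p)=\tilde p$. Its derivative in $\tilde p$ is thus close to the identity, and near zero
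$$|\kappa(z,\tilde p)|\ge\tfrac12|\tilde p-p|.\tag{7}$$

Suppose that $\sigma(z)\sim\sigma(\tilde z)$, by a homotopy of any size. The boundaries agree, so $\tilde z=(x,\nu,\tilde p)$. By (F1), the small cap $g_z\sigma(\tilde z)$ is homotopic to a constant. By Lemma 4, its image under $r$ is $(x,0,k)$ with $k=\kappa(z,\tilde p)$, and $\sigma(x,0,k)$ is also homotopic to a constant. By property 3, $k\in\mathcal N_x$. Uniform discreteness gives $k=0$, and (7) gives $\tilde z=z$.

**Charts.** Let $\mathcal W$ be an open neighbourhood of $0$ on which this injectivity holds. Let $h_\tau$ be a smooth family of caps with $h_0\sim\sigma(z)$ for some $z\in\mathcal W$. By (F1), some flow $g$ fixes every homotopy class and takes $h_0$ to $\sigma(z)$. For small $\tau$ we then have $r(gh_\tau)\in\mathcal W$ and $[h_\tau]=[\sigma r(gh_\tau)]$. So $[\sigma(\mathcal W)]$ is open in $\bar B$, and $[\sigma]$ has a smooth inverse there.

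By Lemma 3, $(\lambda,\nu,p)$ is a chart of $X_2$ near a constant triangle, and the horn map is a projection in this chart. By (F2), $X_2$ is a manifold and the three horn maps are surjective submersions. The construction $h\mapsto\hat h$ gives smooth local sections of $q$, and by (F1) and (F2) there is one through every point of $K_2$.

**The kernel of $dq$.** Clearly $\mathcal H\subset\ker dq$. By (F2) it suffices to prove the converse at a constant. If $dq(Y)=0$, the boundary values of $Y$ vanish, and so $w(\lambda)$ vanishes to first order along $Y$. Lemmas 3 and 4 then give $0=dp(\pi^*Y)=\pm\int\beta$. By Lemma 2, $Y\in\mathcal H$.

**Higher degrees.** Let $n\ge3$ and fix a vertex $j$ of $\Delta^n$. Let $T_n$ be the space of compatible families in $X_2$ indexed by the 2-faces containing $j$. A point of $T_n$ consists of $n$ edges at $j$ and a filler for each pair of them. So $T_n$ is an iterated fibre product along submersions, hence a manifold.

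The map $X_n\to T_n$ is injective by uniqueness of fillers. A smooth family in $T_n$ lifts locally to triangles in $K_2$. It then lifts to $K_n$, by filling the faces containing $j$ in order of increasing dimension. So $X_n\to T_n$ is a diffeomorphism. It factors through the bijective horn map, which is therefore a diffeomorphism too. Thus $X$ is a Lie 2-groupoid.

### 3.4 Necessity

Suppose that $\mathcal M$ is integrable. Define a smooth map near $0\in\mathbb R^m\times C$ by $f(x,k)=q(\hat h)$, where $h=\sigma(x,0,k)$.

Let $Y=(v,\alpha,\beta)$ be the derivative of $\hat h$ at $0$ in the direction $(\dot x,\dot k)$. Then $v(o)=\dot x$. By (1), the derivative of the $b$-component of the prism $\Psi$ in Lemma 3 is closed. It equals $\dot k\,ds\wedge dt$ on $e\times I$, so Stokes' theorem gives $\int\beta=\pm\dot k$.

If $df(\dot x,\dot k)=0$, then $Y\in\mathcal H$, and Lemma 2 gives $\dot x=0$ and $\dot k=0$. Since its domain is finite-dimensional, $f$ is injective near $0$. But $f(x,k)=f(x,0)$ for small $k\in\mathcal N_x$, by Lemmas 3 and 4. Hence such a $k$ is zero, and the monodromy is uniformly discrete. ∎

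## 4. The symplectic form and Dirac structures

Let $\mathcal M$ come from a Courant algebroid, and let $\Omega$ be its symplectic form. Take the Darboux coordinates of [R] associated with a frame of $E$ with constant pairings. In this frame put $T=\langle[\cdot,\cdot],\cdot\rangle$. Equations (1) become
$$dx=\rho a,\qquad da=\rho^*b-\tfrac12[a,a],\qquad db_i=-b\big((\partial_i\rho)a\big)+\tfrac16(\partial_iT)(a,a,a).\tag{8}$$
Evaluating $\Omega$ on two variations of a solution gives a 2-form on $\Sigma$, locally equal to
$$\Omega(Y,Y')=\langle\alpha\wedge\alpha'\rangle+\beta'(v)-\beta(v').\tag{9}$$
Following [Se, SS], put $\omega=\int_{\Delta^2}\Omega$ on $K_2$. It is closed because (9) has constant coefficients. It is normalized, meaning that its pullbacks by degeneracies vanish, because a 2-form on an interval is zero.

Suppose that $E$ is exact, with twisting term $H(X_1,X_2,\cdot)$ in the bracket. Then (8) gives $a=dx+\xi$ and $b_k=d\xi_k+\frac12H_{ijk}dx^i\wedge dx^j$. So solutions are bundle maps $T\Sigma\to T^*M$. If $\chi$ denotes the variation of $\xi$, then (9) equals $d\big(\chi'(v)-\chi(v')+H(v,v',dx)\big)$. Thus $(X,\omega)$ is the $C^\infty$ version of $(\mathrm{LWX}(M),\omega_2^H)$ from [MT].

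In this section we take as generators the Hamiltonian vector fields of compactly supported sections of $E$ and of compactly supported functions on $M$. Then (3) is an $\Omega^\bullet(\Sigma)$-linear combination of symplectic vector fields on $\mathcal M$. So its flow preserves the fibrewise symplectic form, and **flows preserve the 2-form $\Omega(Y,Y')$ pointwise on $\Sigma$**. By (F2), pointwise statements about $\omega$ can be checked at constants.

*Proof of Theorem B(1).* At a constant solution on $\Delta^3$ we have $dv=\rho\alpha$, $d\alpha=\rho^*\beta$ and $d\beta=0$. These equations make (9) closed. So it is closed at every solution, and Stokes' theorem gives multiplicativity: $\sum(-1)^id_i^*\omega=0$.

At a constant triangle, for arbitrary $\varepsilon,\eta$ and constant $v_0$, integration by parts gives
$$\omega(Y_{\varepsilon,\eta},Y)=\oint\big(\langle\varepsilon,\alpha\rangle-\eta(v)\big),\qquad\omega\big((v_0,0,0),Y\big)=\Big(\int\beta\Big)(v_0).\tag{10}$$
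By Lemma 2, $\ker\omega=\mathcal H$ there, and hence everywhere.

Any two points of a fibre of $q$ are related by a flow that preserves both $q$ and $\omega$. Also $\ker dq=\mathcal H$, and $q$ has local sections through every point. So $\omega$ descends to a smooth, closed, multiplicative, weakly nondegenerate form on $X_2$. ∎

*Proof of Theorem B(2).* Let $M'\subset M$ be the base of $\mathcal L$. Its tangent complex is $\operatorname{Ann}(TM')\to D\to TM'$, where $D=D^\perp\subset E|_{M'}$. A homotopy in $\mathcal L$ is a homotopy in $\mathcal M$, so $\mathcal N_x(\mathcal L)\subset\mathcal N_x(\mathcal M)$. Theorem A therefore applies to $\mathcal L$.

Hamiltonian vector fields of functions of degrees $0$ and $1$ that vanish on $\mathcal L$ are tangent to $\mathcal L$. Their leading terms span $\operatorname{Ann}(TM')$ and $D$, so they supply generators for $\mathcal L$. Hence every triangle in $\mathcal L$ is carried to a constant by a flow that preserves both $K_2(\mathcal L)$ and $\omega$. It suffices to work at a constant.

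To see that the map is an immersion, build the charts of Section 3 from coordinates adapted to $\mathcal L$, with cut-off coordinate vector fields as generators. By ODE uniqueness, $\sigma$, $w(\lambda)$ and $h\mapsto\hat h$ for $\mathcal L$ are the restrictions of those for $\mathcal M$. In these charts the map is the inclusion of a complemented linear subspace.

Formula (9) shows that the image is isotropic. Let $Y$ be orthogonal to it. By (10), on the boundary $\alpha$ takes values in $D$ and $v$ in $TM'$, and $\int\beta\in\operatorname{Ann}(TM')$.

Choose an $\operatorname{Ann}(TM')$-valued 1-form $\eta$ with $\int d\eta=\int\beta$. On the boundary, $\alpha-\rho^*\eta$ is $D$-valued and has total integral zero. It is therefore the restriction of $d\varepsilon$ for some $D$-valued function $\varepsilon$ on $\Delta^2$. Choose $v_0\in TM'$ with $v=v_0+\rho\varepsilon$ at one vertex. Then $Y'=(v_0,0,0)+Y_{\varepsilon,\eta}$ is tangent to $K_2(\mathcal L)$, and $Y-Y'\in\mathcal H$ by Lemma 2. So the image equals its orthogonal. ∎

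## 5. A finite-dimensional model

We prove Theorem B(3) using transversals in path space, as is done for Lie algebroids in [CF, Z]. We call $\mathcal G\to X$ an *equivalence* if the following hold.

- It is the identity on objects.
- $\mathcal G_n$ consists of the simplices of $X_n$ together with a lift of each edge to $\mathcal G_1$.
- Each map $X_2\times_{d_j,K_1}\mathcal G_1\to\Lambda_j$ is a surjective submersion.

A *slice* is a smooth map $i:S\to K_1$, with $\dim S=m+\operatorname{rk}E$, such that $\operatorname{im}di+\mathcal H=TK_1$ at every point. Flows carry slices to slices. The endpoint maps $S\to M$ are submersions, because their differentials kill $\mathcal H$.

**Enough slices exist.** Use the chart $(x,A)$ near a constant path. By (2), $\mathcal H$ contains every $(0,\dot A)$ with $P_{x,A}(\dot A,0)=0$. So the slice condition holds wherever $(\dot x,\dot A)\mapsto(\dot x,P_{x,A}(\dot A,0))$ is surjective on $\operatorname{im}di$. This is an open condition, and it gives two kinds of slices.

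First, choose a connection on $E$. Send a small $e\in E$ to the path along which $A$ is parallel with $A(0)=e$. This is a slice on a neighbourhood $S_0$ of the zero section, and the zero section gives the constant paths.

Second, the small paths with $A$ constant in a chart form a slice. Every small path is homotopic to one of these. To see this, put $A_u=(1-u)A+y(u)$, solve $P_{x,A_u}(y'-A,0)=0$ with $y(0)=0$, and use (4).

By (F2) and the second countability of $K_1$, countably many images under flows of slices of the second kind meet every homotopy class of paths. Let $\mathcal G_1$ be their disjoint union with $S_0$. Define $\mathcal G_n$ as above, lifting degenerate edges by the zero section of $S_0$.

**Lemma 5.** *For every slice $S$, the space $X_2\times_{d_j,K_1}S$ is a manifold, and its map to $\Lambda_j$ is a submersion with fibres of dimension $\operatorname{rk}C$.*

*Proof.* By (F2) we may work near a constant triangle, in the chart $(\lambda,\nu,p)$. Put $x=\lambda(o)$. The flow $g^{w(\lambda)}$ takes the $j$-th edge to the top of $\sigma(x,\nu,p)$. This top has coordinates $(x,\nu+y)$, where $y=y(x,\nu,p)\in E$. By (5), $dy=-\ell\,dp$ at the origin.

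For $\varsigma\in S$ write $g^{w(\lambda)}i(\varsigma)=(\tilde x,\tilde\nu+\tilde y)$, with $\tilde\nu\in\mathcal V$ and $\tilde y$ constant. The fibre product is defined by
$$\nu=\tilde\nu(\lambda,\varsigma),\qquad\tilde x-x=0,\qquad\tilde y-y(x,\tilde\nu,p)=0.$$
The first equation eliminates $\nu$. The others form a finite system in the finite-dimensional variables $(\varsigma,p)$, with parameter $\lambda$.

Its derivative is $(\dot\varsigma,\dot p)\mapsto(\dot x,\int\dot A+\ell\dot p)$, where $(\dot x,\dot A)=di(\dot\varsigma)$. On $\mathcal H$ we have $\dot x=0$ and $\int\dot A\in\operatorname{im}\ell$. The slice condition therefore makes the derivative surjective. The implicit function theorem with parameters finishes the proof. ∎

For $S=\mathcal G_1$ this submersion is onto: fill the horn, and move the third edge into $\mathcal G_1$ by (F3). Pulling back to the horns of $\mathcal G$ shows that $\mathcal G_2$ is a manifold of dimension $m+2\operatorname{rk}E+\operatorname{rk}C$ and that its horn maps are surjective submersions. For $n\ge3$ a horn contains all the edges, so the last part of Section 3.3 carries over to $\mathcal G$. Thus $\mathcal G$ is a Lie 2-groupoid equivalent to $X$.

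The pullback of $\omega$ is closed, normalized and multiplicative. For it to be 2-shifted symplectic, Getzler's shuffle pairing must be nondegenerate on the homology of the tangent complex [CZ].

By the construction of $S_0$ and the proof of Lemma 5, this complex is $T^*M\to E\to TM$. An element $e\in E$ corresponds to $\alpha=e\,ds$, and a vector $Y$ in degree 2 corresponds to $\int\beta$. By (9), the components of the pairing are
$$\omega(s_1e,s_0e')-\omega(s_0e,s_1e')=\pm\langle e,e'\rangle,\qquad\omega(s_0s_0v,Y)=\Big(\int\beta\Big)(v).$$
These are nondegenerate on the complex itself, hence on its homology. ∎

## 6. Proof of Corollary C

**Transitive algebroids.** If $\rho$ is onto, then $\ker\rho^*=0$, so the monodromy is zero.

**Doubles.** For $\mathsf A\oplus\mathsf A^*$ we have $\mathcal M=T^*[2]\mathsf A[1]$. Multiplication of the cotangent fibres by any $\tau\in\mathbb R$ is a dg map. So if $k\in\mathcal N_x$, there is a smooth family $\Psi_\tau$ of homotopies from $\iota(0)$ to $\iota(\tau k)$.

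Regard the parameters $w(\Psi_\tau)$ as one parameter on $I^2\times I_\tau$ with no $d\tau$-component. It vanishes on $\partial I^2\times I_\tau$. Its flow takes the constant solution to a homotopy whose slice at $\tau$ is $\iota(\tau k)$. At $\tau=0$, equation (2) gives $k\,ds\wedge dt=d\eta$ with $\eta$ zero on $\partial I^2$. Hence $k=0$.

**A non-integrable example.** Let $H_y$, $y\in\mathbb R$, be a smooth family of closed 3-forms on a manifold $Z$. Over $M=Z\times\mathbb R$ take $E=TZ\oplus T^*Z$, with the bracket twisted by $H_y$ on $Z\times\{y\}$. Then $\ker\rho^*=\mathbb R\,dy$.

By (8), a solution consists of a constant $y$, a bundle map $T\Sigma\to T^*Z$ over some $g:\Sigma\to Z$, and a real 2-form $b_y$ with $db_y=g^*\partial_yH_y$. It follows that
$$\mathcal N_{(z,y)}=\Big\{\Big(\int_{I^3}g^*\partial_yH_y\Big)dy\ :\ g:(I^3,\partial I^3)\to(Z,z)\Big\}.$$
The inclusion $\subset$ is Stokes' theorem. Conversely, let $k$ be such a period. Then $g^*\partial_yH_y-k\,du\wedge ds\wedge dt$ has integral zero, so it equals $db'$ with $b'$ zero on $\partial I^3$. The zero bundle map over $g$, together with $b_y=b'+uk\,ds\wedge dt$, is a homotopy from $\iota(0)$ to $\iota(k\,dy)$.

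Take $Z=S^3$ and $H_y=y^2\mathrm{vol}$, with total volume one. Then $\mathcal N_{(z,y)}=2y\mathbb Z\,dy$. Each group is discrete, but they are not uniformly discrete near $y=0$. By Theorem A, $E$ is not integrable. ∎

## 7. Proof of Theorem D

We use the setting of [MT], with twisting term $H(X_1,X_2,\cdot)$. Let $\mathfrak C_1$ be the Banach manifold of $C^1$ paths $\xi$ in $T^*M$ with $C^2$ base path $\gamma$. It carries the form
$$\omega_1\big((v,\chi),(v',\chi')\big)=\int_0^1\big(\chi'(v)-\chi(v')+H(v,v',\dot\gamma)\big)\,ds.$$
Let $\mathfrak B\subset\mathfrak C_1^3$ be the manifold of triangles of paths. By [MT, Lemma 2.8], the boundary map $\mathrm{LWX}_2(M)\to\mathfrak B$ is a local diffeomorphism. Its fibres record the relative homotopy class of a filling disc in $M$. The form $\omega_2^H$ is the pullback of the alternating sum of three copies of $\omega_1$.

Let $\mathsf G$ be the source-simply-connected Lie groupoid of $D$. Consider the $C^2$ maps $\phi:\Delta^2\to\mathsf G$ that lie in one source fibre and send the vertex $0$ to a unit. By definition, $L_D\subset\mathrm{LWX}_2(M)$ is the image of these maps under the right logarithmic derivative followed by projection to $T^*M$. The pullback of $\omega_2^H$ to the space of these maps vanishes [MT, Theorem 4.4].

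**Paths.** Let $\mathcal P\subset\mathfrak C_1$ consist of the paths with $a=\dot\gamma+\xi\in D$. Choose a connection on $E=TM\oplus T^*M$ preserving $D$, and transport $a(s)$ back to $\gamma(0)$. This identifies $\mathfrak C_1$ with an open subset of the bundle with fibres $C^1(I,E_x)$; the inverse is obtained by solving an ODE. The subset $\mathcal P$ corresponds to $C^1(I,D_x)$, so it is a split submanifold.

We use the following facts from [CF, §§1, 4].

- $\mathcal P$ is the space of $C^2$ paths in source fibres of $\mathsf G$ starting at units. The endpoint map $\mathcal P\to\mathsf G$ is a submersion.
- The tangent vectors with $v(0)=0$ are the variations $Y_e$ by right translates of $C^2$ sections $e$ of $\gamma^*D$ with $e(0)=0$. The vector $Y_e$ fixes the endpoint exactly when $e(1)=0$.
- Extend $e$ to a time-dependent section $e_s=W_s+Z_s$ of $D$. In a local trivialization, $Y_e$ varies $\gamma$ by $W_s$ and $a$ by $\partial_se_s-[e_s,a(s)]$, where $a(s)$ is extended as a constant section.

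Writing out the bracket in coordinates gives
$$Y_e=\big(W,\ \ \partial_sZ-\xi_j\,dW^j+\iota_{\dot\gamma}dZ-H(W,\dot\gamma,\cdot)\big).$$
As in [CaF, BCWZ], consider the function $J_e=\int_0^1\big(\xi(W_s)+Z_s(\dot\gamma)\big)ds$ on $\mathfrak C_1$. It vanishes on $\mathcal P$. One integration by parts gives
$$\omega_1(Y_e,Y')=dJ_e(Y')-Z_1\big(v'(1)\big).\tag{11}$$
Along $\mathcal P$, in the chart above, $dJ_e$ pairs $e$ with the variation of $a$ modulo $D$. Since $D=D^\perp$, a vector is tangent to $\mathcal P$ if it is annihilated by every $dJ_e$ with $e(0)=e(1)=0$.

**$L_D$ is a submanifold.** Let $\mathcal T\subset\mathcal P^3$ be the preimage of the graph of multiplication under the submersion $\mathcal P^3\to\mathsf G^3$. It is a split embedded submanifold of $\mathfrak B$. Its preimage $\tilde{\mathcal T}\subset\mathrm{LWX}_2(M)$ is therefore a split embedded submanifold, and it contains $L_D$. We show that $L_D$ is open in $\tilde{\mathcal T}$.

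Points of $\mathcal T$ are the edgewise $C^2$ maps $\partial\Delta^2\to\mathsf G$ that lie in one source fibre and send $0$ to a unit. Given $\phi$, write the velocity of $u\mapsto\phi(uz)$ as $\sum f^i(z,u)e_i^R$. Here the $e_i^R$ are the right-invariant vector fields of compactly supported sections of $D$, and the $f^i$ are continuous and vanish at $z=0$.

Approximate the $f^i$ uniformly by smooth functions vanishing at $z=0$. The inverse time-one flows form a smooth family of source-preserving diffeomorphisms of $\mathsf G$, indexed by $z\in\Delta^2$. They move every $\phi(z)$ into one coordinate ball about a unit, in which the source map is a projection.

In this ball, a small perturbation in $\mathcal T$ of the boundary values extends linearly to a $C^2$ map in one source fibre that is uniformly close to the original. Hence the nearby points of $\tilde{\mathcal T}$ belong to $L_D$. The same extension applies to tangent vectors. So $L_D$ is an embedded isotropic submanifold, with the tangent spaces of $\mathcal T$.

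**$L_D$ is coisotropic.** Let $Y=(Y_0,Y_1,Y_2)\in T\mathfrak B$ be orthogonal to $T\mathcal T$. A vector $Y_e$ with $e(0)=e(1)=0$, placed on a single edge, is tangent to $\mathcal T$. By (11), each $Y_i$ is therefore tangent to $\mathcal P$.

The projection of $\mathcal T$ to the composable pairs formed by the edges $0$ and $2$ is a submersion. Since $T\mathcal T$ is isotropic, we may subtract an element of it and assume that $Y_0=Y_2=0$. Then the base component of $Y_1$ vanishes at both ends. So $Y_1=Y_e$ with $e(0)=0$, and the vector part of $e(1)$ is zero.

Every $Y'\in T\mathcal P$ is the middle component of a vector in $T\mathcal T$. Since $dJ_e(Y')=0$, equation (11) gives $Z_1(v'(1))=0$. The vector $v'(1)$ is arbitrary, because the target map of $\mathsf G$ is a submersion. Hence $e(1)=0$, and so $Y\in T\mathcal T$. ∎
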